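\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{quest*}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\renewcommand{\L}{\Lambda}
\newcommand{\C}{\mathscr{C}}
\newcommand{\cu}{\subseteq}
\newcommand{\bs}{\backslash}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\St}{st}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}

\begin{document}

\title[Residually finite groups quasi-isometric to RAAGs]{Residually finite groups quasi-isometric to right-angled Artin groups}
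\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group quasi-isometric to a right-angled Artin group $G$ with finite outer automorphism group is commensurable with $G$ if and only if it is residually finite. Thus almost all right-angled Artin groups are quasi-isometrically rigid within the class of residually finite groups, although almost none are rigid among all groups.

For residually finite groups, this gives a positive answer to a question recorded by Fioravanti about virtual actions on the universal cover of the Salvetti complex. Without residual finiteness, we show that the answer is negative whenever the defining graph contains an induced $4$--cycle.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group is \emph{quasi-isometrically rigid} if all finitely generated groups quasi-isometric to it are commensurable with it, in the sense of having isomorphic finite-index subgroups. Among right-angled Artin groups, free groups and free abelian groups are rigid. The group $F_2\times F_2$ is not, because products of trees admit irreducible lattices \cite{BM,Wise-CSC}.

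Let $A_{\G}$ be the right-angled Artin group on a finite graph $\G$, and let $X_{\G}$ be the universal cover of its Salvetti complex. For almost every $\G$, the group $\out A_{\G}$ is finite \cite{CF,Day}. In this case, work of Bestvina--Kleiner--Sageev \cite{BKS} and Huang \cite{Huang-GT} describes all quasi-isometries of $A_{\G}$, and Huang and Kleiner \cite{HK} deduced that every group $H$ quasi-isometric to $A_{\G}$ is cocompactly cubulated. The remaining problem, posed in \cite[Question~1.10]{HK} and \cite[Question~1.1]{Huang-IM}, is to decide when $H$ is commensurable with $A_{\G}$.

Huang proved that this always happens if, in addition, $\G$ is star-rigid and has no induced $4$--cycles \cite[Theorem~1.2]{Huang-IM}. He also showed that a single induced $4$--cycle destroys rigidity \cite[Theorem~1.3]{Huang-IM}, so his theorem misses almost all graphs. For arbitrary $\G$, Shepherd \cite{Shepherd} established commensurability under two strong hypotheses on $H$: it must be a uniform lattice in $\aut X_{\G}$, and all its convex subgroups must be separable.

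Even the first of these hypotheses is problematic. Fioravanti \cite{Fio} proved that $\aut X_{\G}$ is the full automorphism group of the contact graph of $X_{\G}$, in analogy with Ivanov's theorem on curve graphs. He observed that quasi-isometries need not act on the contact graph, and recorded the following question of a referee.

\begin{quest*}
Suppose that $\out A_{\G}$ is finite. Must every group quasi-isometric to $A_{\G}$ have a finite-index subgroup acting properly and cocompactly on $X_{\G}$?
\end{quest*}

Our main result is that residual finiteness is the only obstruction to commensurability. It will be deduced from Theorem~\ref{general}, which holds for every graph.

\begin{thm*}\hypertarget{main}{}
Let $\G$ be a finite graph with $\out A_{\G}$ finite, and let $H$ be a finitely generated group quasi-isometric to $A_{\G}$. The following are equivalent:
\begin{enumerate}
\item $H$ is residually finite;
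\item $H$ is linear;
\item a finite-index subgroup of $H$ acts freely and cocompactly on $X_{\G}$, and the quotient is a special cube complex;
\item $H$ is commensurable with $A_{\G}$.
\end{enumerate}
\end{thm*}

Some hypothesis on $\G$ is needed: irreducible $S$--arithmetic lattices in products of two trees are linear and quasi-isometric to $F_2\times F_2$, but not commensurable with it.

The main idea is to eliminate a holonomy, a strategy that goes back to Haglund \cite{Haglund} and also underlies \cite{Huang-IM,Shepherd}. The group $H$ permutes the parallelism classes of standard lines in $A_{\G}$, but the stabiliser of a class need not act isometrically in the direction of its lines. Residual finiteness easily implies that these stabilisers are separable. It gives no direct control on their finite-index subgroups, which is where the holonomy is detected.

To gain this control, we view $A_{\G}$ as a chamber system and take successive quotients in which more and more residues become finite. At each stage, the types that have been made finite are the cliques of a graph, much as for Artin groups of type FC \cite{CD}, and we pass to the next stage by adding one edge to this graph. The residues affected by this step have \emph{virtually free} stabilisers, even when $H$ contains $F_2\times F_2$. A theorem of Huang and Wise \cite{HuW} supplies compatible finite quotients of these stabilisers. A theorem of Otto \cite{Otto} allows us to choose them without creating new quadrilaterals of residues, which keeps the induction going.

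We also obtain the following. Part~(2) relies on the work of Horbez and Huang \cite{HH}, to which we refer for the terminology.

\begin{cor*}\hypertarget{corollary}{}
Let $H$ be a countable, residually finite group. Then $H$ is commensurable with $A_{\G}$ in each of the following cases:
\begin{enumerate}
\item no two vertices of $\G$ have the same link, and $H$ is a uniform lattice in $\aut X_{\G}$;
\item $\out A_{\G}$ is finite, the finite subgroups of $H$ have bounded order, and there is an $(L^1,L^0)$--measure equivalence coupling from $H$ to $A_{\G}$.
\end{enumerate}
\end{cor*}

The \hyperlink{main}{Theorem} answers the Question positively for residually finite groups. For general groups, the answer is negative for almost every graph, as we show in Proposition~\ref{counterexample}.

\begin{prop*}\hypertarget{negative}{}
Suppose that $\out A_{\G}$ is finite and that $\G$ contains an induced $4$--cycle. Then there is a torsion-free group quasi-isometric to $A_{\G}$ none of whose finite-index subgroups acts properly and cocompactly on $X_{\G}$ by automorphisms.
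\end{prop*}

When $A_{\G}$ splits as a direct product, this already follows from a stronger result of Horbez and Huang \cite[Theorem~4]{HH}. Like theirs, and like those of \cite[Theorem~1.8]{Huang-IM}, our examples are built from irreducible lattices in products of trees.

\section{Preliminaries.}

We assume familiarity with $\mathrm{CAT}(0)$ cube complexes and Bass--Serre theory. Numbered references to \cite{HH,HK,Huang-IM,HuW,Otto,Shepherd} follow the arXiv versions.

Write $A=A_{\G}$ and $X=X_{\G}$. We identify $X^{(0)}$ with $A$, equipped with its word metric $d$. For a set $\Sigma$ of vertices of $\G$, let $A_{\Sigma}$ be the subgroup that it generates. A \emph{standard flat} is a coset $gA_{\Sigma}$ where $\Sigma$ is a clique, possibly empty. It is a \emph{line} if $\Sigma$ is a single vertex. Two lines are \emph{parallel} if they cross the same hyperplanes or, equivalently, if they are at finite Hausdorff distance.

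A \emph{wall} is a parallelism class $w$ of lines. If $g\gen{s}\in w$, then the lines of $w$ are the cosets $gh\gen{s}$ with $h\in A_{\lk s}$. Their union $P_w:=gA_{\St s}$ is convex, and we say that $w$ \emph{passes through} its points. The cosets $gs^kA_{\lk s}$ are the \emph{levels} of $w$. Each level meets each line of $w$ exactly once, so the set $Z_w$ of levels is a copy of $\Z$.

Each hyperplane of $X$ is crossed by the lines of a unique wall, to which it is said to belong. Two distinct walls \emph{cross} if they contain lines lying in a common $2$--dimensional standard flat. This happens exactly when the hyperplanes of one are transverse to those of the other. The hyperplanes that separate points of $P_w$ are those of $w$ and of the walls crossing $w$. Given distinct walls $u,w$ and a line $\ell\in w$ meeting $P_u$, we have $\ell\cu P_u$ if $u$ and $w$ cross, and $\#(\ell\cap P_u)=1$ otherwise.

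A bijection of $A$ is \emph{flat-preserving} if it and its inverse take standard flats onto standard flats. Such a bijection permutes lines, walls and levels, and it preserves crossing. The following is due to Huang \cite{Huang-GT}, extending \cite{BKS}; we quote it from \cite[Theorem~1.3]{HK}.

\begin{thm}\label{vertex rigidity}
Suppose that $\out A$ is finite and $A\not\cong\Z$. Then every quasi-isometry of $A$ is at finite distance from a unique flat-preserving bijection, and this distance is bounded in terms of the quasi-isometry constants.
\end{thm}

\begin{defn}
An action of a group $H$ on the set $A$ is \emph{tame} if it has finite stabilisers and finitely many orbits, and if there is $\kappa\geq 1$ such that all elements of $H$ act as flat-preserving $\kappa$--bi-Lipschitz bijections.
\end{defn}

In this case, the \v{S}varc--Milnor argument shows that $H$ is finitely generated and that its orbit maps are quasi-isometries.

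\begin{lem}\label{tame exists}
Suppose that $\out A$ is finite and $A\not\cong\Z$. Then every finitely generated group quasi-isometric to $A$ has a tame action on $A$, and any two such actions are conjugate by a flat-preserving bijection.
\end{lem}
\begin{proof}
The group has a proper cobounded quasi-action on $A$. Replace each quasi-isometry with the bijection provided by Theorem~\ref{vertex rigidity}. By uniqueness, this yields an action. It is tame, because bijective quasi-isometries of $A$ with uniform constants are uniformly bi-Lipschitz. Given two tame actions, their orbit maps yield a coarsely equivariant quasi-isometry of $A$. By uniqueness again, the associated flat-preserving bijection is equivariant.
\end{proof}

We will need three further results from the literature. The first combines \cite[Corollary~1.7]{Shepherd} with the separability of convex subgroups of special groups \cite[Corollary~7.9]{HW}.

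\begin{thm}[Shepherd]\label{shepherd}
Let $\G$ be any finite graph. If a group acts freely and cocompactly on $X_{\G}$ with special quotient, then it is commensurable with $A_{\G}$.
\end{thm}

The second is \cite[Theorem~1.3]{HuW}, which rests on Wise's malnormal special quotient theorem. We only state it for virtually free vertex groups.

\begin{thm}[Huang--Wise]\label{huang-wise}
Let $\Pi$ be the fundamental group of a finite graph of finitely generated virtually free groups. Suppose that each vertex group $V$ contains only finitely many $V$--conjugacy classes of infinite subgroups of the form $V\cap D$, where $D$ is an intersection of $\Pi$--conjugates of vertex groups. Then every finitely generated subgroup of a vertex group is separable in $\Pi$.
\end{thm}

Given a covering of graphs and a set $\alpha$ of edges of the base, an \emph{$\alpha$--path} is a path in the cover, possibly constant, all of whose edges project into $\alpha$. The third result is the existence of finite, fully symmetric, $4$--acyclic groupoids over the complete graph $K_n$ \cite[Theorem~9.4]{Otto}. We state it in terms of the Cayley graph of the groupoid.

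\begin{thm}[Otto]\label{otto}
For each $n\geq 2$, there is a finite regular cover $\widehat K_n\to K_n$ to which all automorphisms of $K_n$ lift, with the following property. Let $2\leq k\leq 4$. For $i\in\Z/k\Z$, let $\alpha_i$ be sets of edges of $K_n$ and let $p_i$ be vertices of $\widehat K_n$, such that $p_i$ is joined to $p_{i+1}$ by an $\alpha_i$--path. Then, for some $i$, there is a vertex $q$ joined to $p_i$ by an $(\alpha_{i-1}\cap\alpha_i)$--path and to $p_{i+1}$ by an $(\alpha_i\cap\alpha_{i+1})$--path.
\end{thm}

\begin{lem}\label{otto covers}
Fix $n\geq 2$. We can assign a finite regular cover $\widehat\Omega\to\Omega$ to each connected simplicial graph $\Omega$ with at most $n$ vertices, so that the following hold.
\begin{enumerate}
\item For every embedding $\Omega'\hookrightarrow\Omega$, each component of the pullback of $\widehat\Omega$ is isomorphic to the cover $\widehat{\Omega}'$.
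\item For $i\in\Z/4\Z$, let $\alpha_i$ be sets of edges of $\Omega$ and let $p_i$ be vertices of $\widehat\Omega$, such that $p_i$ is joined to $p_{i+1}$ by an $\alpha_i$--path. Then these four paths can be chosen so that their concatenation is null-homotopic.
\end{enumerate}
\end{lem}
\begin{proof}
Embed $\Omega$ in $K_n$ and let $\widehat\Omega$ be a component of its preimage in $\widehat K_n$. Any two embeddings differ by an automorphism of $K_n$, so the cover does not depend on these choices. Part~(1) follows.

We prove part~(2) for cyclic sequences of any length $k\leq 4$, by induction on $k$. If $k=1$, take the constant path. Otherwise, let $i$ and $q$ be as in Theorem~\ref{otto}, with paths $\delta$ from $p_i$ to $q$ and $\delta'$ from $q$ to $p_{i+1}$. Deleting $\alpha_i$ and replacing $p_i,p_{i+1}$ with $q$, we obtain a shorter sequence of the same kind, hence a null-homotopic loop through $q$. Insert $\delta^{-1}(\delta\delta')\delta'^{-1}$ into this loop at $q$. The three inserted pieces are an $\alpha_{i-1}$--path, an $\alpha_i$--path and an $\alpha_{i+1}$--path, as required.
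\end{proof}

\section{Filling chamber systems.}\label{filling section}

Throughout this section, $\Delta$ is a finite simplicial graph with vertex set $I$. For $S,S'\cu I$, we write $S\perp S'$ if each vertex of $S$ is adjacent in $\Delta$ to each vertex of $S'$. We denote by $S^{\perp}$ the largest set with $S\perp S^{\perp}$.

A \emph{chamber system} over $I$ is a set $\C$ of \emph{chambers} with an equivalence relation $\sim_i$ for each $i\in I$. For $J\cu I$, a \emph{$J$--residue} is a class of the equivalence relation generated by the $\sim_j$ with $j\in J$. It is itself a chamber system over $J$. We regard the \emph{type} $J$ as part of the residue, so $R'\cu R$ means that both the types and the sets of chambers are nested. We always assume that $\C$ is a single $I$--residue. A \emph{quadrilateral} is a family of residues $R_i$, indexed by $\Z/4\Z$, with $R_i\cap R_{i+1}\neq\emptyset$ for all $i$.

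Given a $J$--residue $R$ and distinct $a,b\in J$, let $T_{ab}(R)$ be the following connected bipartite graph. Its vertices are the residues in $R$ of types $J-\{a\}$ and $J-\{b\}$, its edges are the residues in $R$ of type $J-\{a,b\}$, and incidence is inclusion. For a residue $Y\cu R$, the edges meeting $Y$ form a connected subgraph $t(Y)$, whose vertices are exactly the vertices meeting $Y$.

\begin{defn}\label{system}
Let $\Theta$ be a graph with vertex set $I$ that contains $\Delta$. Let a group $\L$ act on a chamber system $\C$ freely, with finitely many orbits, and preserving each relation $\sim_i$. Write $\L_R$ for the stabiliser of a residue $R$. We call $(\C,\L)$ a \emph{$\Theta$--system} if the following hold.
\begin{itemize}
\item[(C)] If $i,j$ are adjacent in $\Delta$ and $x\sim_i y\sim_j z$, then there is a chamber $y'$ with $x\sim_j y'\sim_i z$.
\item[(Q)] For every quadrilateral $(R_i)$ with types $J_i$, there are sets $S\cu J_1\cap J_3$ and $S'\cu J_2\cap J_4$ with $S\perp S'$, and an $(S\cup S')$--residue that meets all four sets $R_i\cap R_{i+1}$.
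\item[(T)] The graph $T_{ab}(R)$ is a tree whenever $a,b$ are distinct elements of the type of $R$ that are not adjacent in $\Theta$.
\item[(H)] For every $J$--residue $F$, the following subgroup $\L^0_F$ has finite index in $\L_F$: it consists of the elements that preserve every $J$--residue in the $(J\cup J^{\perp})$--residue containing $F$.
\end{itemize}
The system is \emph{filled} if all residues whose type is a clique of $\Theta$ are finite.
\end{defn}

Only~(T) involves $\Theta$; the symbol $\perp$ always refers to $\Delta$. Condition~(Q) is modelled on the flat rectangles found in median and quasi-median graphs (cf.\ \cite{Genevois}). By~(C), if $S\perp S'$, then an $S$--residue and an $S'$--residue meet as soon as they lie in a common $(S\cup S')$--residue. Note also that $\L_R$ acts on $R$ with finitely many orbits, and that $R'\cu R$ implies $\L_{R'}\leq\L_R$.

If $N\lhd\L$, then $N\bs\C$ is a chamber system on which $\L/N$ acts freely. Its residues, and their stabilisers, are the images of those of $\C$. Thus conditions~(C) and~(H) pass to all such quotients.

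A \emph{bridge} between two residues is a residue that meets both.

\begin{lem}\label{consequences}
Let a chamber system satisfy~{\rm (C)} and~{\rm (Q)}. Let $R,R'$ be residues of types $J,J'$.
\begin{enumerate}
\item If $R\cap R'$ is nonempty, then it is a $(J\cap J')$--residue.
\item Any three pairwise-intersecting residues have a common chamber.
\item There is a unique set $B\cu I$ such that every bridge between $R$ and $R'$ contains a bridge of type $B$. All bridges of type $B$ lie in a single residue $P(R,R')$ of type $B\cup(J\cap J'\cap B^{\perp})$.
\end{enumerate}
\end{lem}
\begin{proof}
For part~(1), take $x,y\in R\cap R'$ and apply~(Q) to $(R,\{x\},R',\{y\})$, where the singletons have empty type. For part~(2), apply~(Q) to $(R_1,R_2,R_3,R_3)$. The resulting residue is contained in $R_3$ and meets $R_1\cap R_2$.

For part~(3), choose a bridge $R_2$ of minimal type $B$, and let $R_4$ be any bridge. Applying~(Q) to $(R,R_2,R',R_4)$, we obtain sets $S,S'$ and a residue $P$. Both $R$ and $R'$ contain $S$--residues of $P$, so every $S'$--residue of $P$ is a bridge. Both $R_2$ and $R_4$ contain such an $S'$--residue. By minimality $S'=B$, and so $R_4$ contains a bridge of type $B$. If $R_4$ itself has type $B$, then $R_2$ and $R_4$ lie in $P$, whose type is contained in $B\cup(J\cap J'\cap B^{\perp})$. Uniqueness of $B$ is clear.
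\end{proof}

Our first goal is to show that~(Q) can be checked locally when passing to a quotient.

\begin{prop}\label{filling}
Let $(\C,\L)$ be a $\Theta$--system, and let $\Theta'\supseteq\Theta$ be a graph on $I$. For each residue $R$ whose type is a clique of $\Theta'$, let $N_R\leq\L_R$ be a finite-index subgroup. Suppose that:
\begin{itemize}
\item $gN_Rg^{-1}=N_{gR}$ for all $g\in\L$;
\item $N_{R'}=N_R\cap\L_{R'}$ whenever $R'\cu R$;
\item each $N_R\bs R$ satisfies~{\rm (Q)}.
\end{itemize}
Let $N\lhd\L$ be generated by the $N_R$. Then $N\cap\L_R=N_R$ for all these $R$, and $(N\bs\C,\L/N)$ is a filled $\Theta'$--system.
\end{prop}
\begin{proof}
For an arbitrary residue $Z$, let $N_Z\lhd\L_Z$ be generated by the given subgroups $N_R$ with $R\cu Z$, and set $\bar Z=N_Z\bs Z$. We prove the following by induction on the size of the type of $Z$. Together, these statements imply the proposition.
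\begin{itemize}
\item[(i)] For all $Y\cu Z$, we have $N_Z\cap\L_Y=N_Y$. Equivalently, the map $\bar Y\to\bar Z$ is injective.
\item[(ii)] If $a,b$ are distinct elements of the type of $Z$ that are not adjacent in $\Theta'$, then $T_{ab}(\bar Z)$ is a tree.
\item[(iii)] $\bar Z$ satisfies~(Q).
\end{itemize}
If the type of $Z$ is a clique of $\Theta'$, these hold by hypothesis. Otherwise, let $a,b$ be any pair as in~(ii).

Every residue in $Z$ of clique type lies in a vertex of the tree $T_{ab}(Z)$. So $N_Z$ is generated by the groups $N_U$, as $U$ varies among the vertices. By induction, $N_U\cap\L_E=N_E$ for each edge $E$ at $U$. Hence $\L_Z/N_Z$ is the fundamental group of a graph of groups with vertex groups $\L_U/N_U$, edge groups $\L_E/N_E$, and injective edge maps. Its Bass--Serre tree is $T:=N_Z\bs T_{ab}(Z)=T_{ab}(\bar Z)$. This proves~(ii), and it shows that $N_Z\cap\L_U=N_U$. Thus the vertices of $T$ are copies of the systems $\bar U$, in which Lemma~\ref{consequences} holds by induction.

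If the type of $Y$ misses $a$ or $b$, then $Y$ lies in a vertex and~(i) follows by induction. Suppose that the type of $Y$ contains $a$ and $b$, and that $Y\neq Z$. By induction, each vertex of $T_{ab}(\bar Y)$ embeds into a vertex of $T$. Applying Lemma~\ref{consequences}(1) inside the latter, we see that the map $T_{ab}(\bar Y)\to T$ is locally injective. It is therefore injective, and so is $\bar Y\to\bar Z$. This proves~(i).

For the proof of~(iii), all residues are taken in $\bar Z$. We start with two observations.

First, if a residue $Y$ meets a vertex $U$ of $T$, then $Y\cap U$ is a single residue. If the type of $Y$ contains $a$ and $b$, this is the injectivity that we have just proved. Otherwise $Y$ lies in a vertex $U_0$. Then either $U=U_0$, or $U\cap U_0$ is an edge and we can apply Lemma~\ref{consequences}(1) in $U_0$.

Second, if $Y\cap Y'\neq\emptyset$, then $Y\cap Y'$ meets every vertex of the subtree $t(Y)\cap t(Y')$. Indeed, it meets some vertex of this subtree. Whenever it meets a vertex $U$, it also meets all edges of the subtree at $U$, by Lemma~\ref{consequences}(2) in $U$.

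Now let $(R_i)$ be a quadrilateral with types $J_i$. Consecutive subtrees $t(R_i)$ intersect, so two opposite ones intersect as well. By symmetry, we can assume that $t:=t(R_1)\cap t(R_3)$ is nonempty. By the Helly property for trees, there are vertices $U_2\in t\cap t(R_2)$ and $U_4\in t\cap t(R_4)$. By the two observations, $R_j\cap U_j$ is a bridge between $R_1\cap U_j$ and $R_3\cap U_j$ for $j=2,4$.

For each vertex $U$ of $t$, let $B_U$ be the set that Lemma~\ref{consequences}(3) associates with the residues $R_1\cap U$ and $R_3\cap U$ of $U$. An edge of $t$ is a bridge in both of its endpoints $U,U'$. So it contains bridges of both types $B_U$ and $B_{U'}$, and each of these lies in both $U$ and $U'$. It follows that $B_U=B_{U'}$. Call this common value $B$, and set $S=J_1\cap J_3\cap B^{\perp}$.

The bridges of type $B$ inside one vertex of $t$ lie in a single $(S\cup B)$--residue, and adjacent vertices share such a bridge. Hence one $(S\cup B)$--residue $P$ contains all bridges of type $B$ in all vertices of $t$. One of these bridges lies in $R_2$, and another lies in $R_4$. Thus $B\cu J_2\cap J_4$, and $P$ meets all four sets $R_i\cap R_{i+1}$. This proves~(iii).
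\end{proof}

Next, we explain how to add an edge to $\Theta$. Until the end of the proof of Proposition~\ref{add edge}, fix a filled $\Theta$--system $(\C,\L)$ and distinct elements $a,b\in I$ that are not adjacent in $\Theta$. Let $\Theta'$ be obtained from $\Theta$ by joining $a$ to $b$. We call a residue \emph{new} if its type is a clique of $\Theta'$ containing both $a$ and $b$.

All subtrees $t(Y)$ are now taken in the tree $T_{ab}(\C)$. If $R$ is new, then Lemma~\ref{consequences}(1) identifies $T_{ab}(R)$ with $t(R)$. The vertices of $T_{ab}(R)$ are finite residues, so this tree is locally finite and $\L_R$ acts on it properly and cocompactly. In particular, $\L_R$ is finitely generated and virtually free.

\begin{lem}\label{stature}
Let $R$ be new. Up to conjugacy in $\L_R$, there are only finitely many infinite subgroups of the form $D=\L_R\cap\bigcap_{R'\in\mathscr{R}}\L_{R'}$, where $\mathscr{R}$ is a set of new residues.
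\end{lem}
\begin{proof}
Among the residues $F\cu R$ that are preserved by a finite-index subgroup $D_0\leq D$, choose one of minimal type $J$. Since $D_0$ is infinite, so is $F$, and hence $F$ is new. We claim that $\L^0_F\leq D$.

Consider $R'\in\mathscr{R}$, of type $J'$. Let $B$ and $P=P(F,R')$ be given by Lemma~\ref{consequences}(3), and set $S=J\cap J'\cap B^{\perp}$. The group $D_0$ preserves $P$, hence also the residue $F\cap P$, which has type $S\cup(B\cap J)$.

Being an infinite subgroup of $\L_R$, the group $D_0$ contains a hyperbolic isometry of $t(R)$. Its axis lies in $t(F)\cap t(R')$, so the edges of the axis are bridges between $F$ and $R'$. Hence $a,b\notin B$, and $B\cap J$ is a clique of $\Theta$. Every $S$--residue in $F\cap P$ meets a given $(B\cap J)$--residue in $F\cap P$, and the latter is finite. So $F\cap P$ contains only finitely many $S$--residues, and each is preserved by a finite-index subgroup of $D_0$. By minimality, $S=J$.

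It follows that $J\cu J'$, that $B\cu J^{\perp}$, and that $F\cu P$. As $R'$ meets $P$, it contains a $J$--residue of $P$. This $J$--residue is preserved by $\L^0_F$, and therefore so is $R'$. This proves the claim.

By~(H), the subgroup $\L^0_F$ has finite index in $\L_F$, which contains $D_0$. So $\L^0_F$ has finite index in $D$. There are finitely many $\L_R$--orbits of residues $F\cu R$. Finally, an infinite, finitely generated subgroup of a virtually free group has finite index in its commensurator, so it has only finitely many finite-index overgroups.
\end{proof}

\begin{lem}\label{matching}
There are finite-index subgroups $L_R\leq\L_R$, for all new residues $R$, such that:
\begin{enumerate}
\item $gL_Rg^{-1}=L_{gR}$ for $g\in\L$, and $L_{R'}=L_R\cap\L_{R'}$ for new residues $R'\cu R$;
\item no nontrivial element of $L_R$ moves a vertex of $t(R)$ by at most $2$;
\item if $Y\cu R$ is any residue and $g\in L_R$ satisfies $gt(Y)\cap t(Y)\neq\emptyset$, then $g\in\L_Y$.
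\end{enumerate}
\end{lem}
\begin{proof}
The elements of $\L_R$ excluded by~(2) form finitely many conjugacy classes. For each $Y$, those excluded by~(3) form finitely many double cosets $\L_Yg\L_Y$ with $g\notin\L_Y$, and there are finitely many $\L_R$--orbits of residues $Y\cu R$. Finitely generated subgroups of $\L_R$ are separable by M.~Hall's theorem. Hence there is a finite-index subgroup $M_R\lhd\L_R$ satisfying~(2) and~(3). We choose the $M_R$ equivariantly, and we look for subgroups $L_R\leq M_R$ satisfying~(1).

Form a graph whose vertices are the new residues, joining $R'$ to $R$ whenever $R'\subsetneq R$. The group $\L$ acts on it without inversions and with finite quotient, and the edge from $R'$ to $R$ has stabiliser $\L_{R'}$. We can treat each $\L$--orbit of components separately. Let $\mathscr{G}$ be a component, and let $\Pi$ be the fundamental group of the quotient graph of groups of $\mathscr{G}$ by its stabiliser. The Bass--Serre tree of $\Pi$ is the universal cover of $\mathscr{G}$, and the natural map $\Pi\to\L$ takes vertex and edge stabilisers isomorphically onto those of $\mathscr{G}$.

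An intersection of vertex stabilisers in $\Pi$ is the pointwise stabiliser of a subtree. By uniqueness of path lifting, it is mapped isomorphically onto the pointwise stabiliser of the image of this subtree in $\mathscr{G}$. Thus Lemma~\ref{stature} shows that $\Pi$ satisfies the hypothesis of Theorem~\ref{huang-wise}. Since the groups $M_R$ are then separable in $\Pi$, there is a finite-index subgroup $\Pi'\lhd\Pi$ whose intersection with each vertex stabiliser maps into the corresponding $M_R$. Define $L_R$ to be the image of this intersection. As $\Pi'$ is normal, $L_R$ does not depend on the chosen lift of $R$, and~(1) holds.
\end{proof}

\begin{prop}\label{add edge}
There is $N\lhd\L$ such that $(N\bs\C,\L/N)$ is a filled $\Theta'$--system, and $N\cap\L_R$ is trivial whenever the type of $R$ is a clique of $\Theta$.
\end{prop}
\begin{proof}
For new $R$, Lemma~\ref{matching} shows that $L_R$ acts freely on $t(R)$, and that $\Omega_R:=L_R\bs t(R)$ is a finite simplicial graph. It also shows that inclusions $R'\cu R$ of new residues induce embeddings $\Omega_{R'}\hookrightarrow\Omega_R$. The graphs $\Omega_R$ have bounded size, so we can apply Lemma~\ref{otto covers} with a single value of $n$. Let $N_R\leq L_R$ be the subgroup corresponding to the cover $\widehat\Omega_R$. If the type of $R$ is a clique of $\Theta$, set $N_R=\{1\}$.

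It suffices to verify the three hypotheses of Proposition~\ref{filling}. The first two follow from Lemma~\ref{otto covers}(1), together with the fact that the $N_R$ are torsion-free. For the third, we only need to consider new residues $R$. Since $R$ satisfies~(Q), it is enough to show that every quadrilateral in $N_R\bs R$ is the image of a quadrilateral in $R$.

Lift the four sides one after another. We obtain residues $R_1,\dots,R_4\cu R$ and chambers $x_1,\dots,x_5$ such that $x_i,x_{i+1}\in R_i$ and $x_5=gx_1$ for some $g\in N_R$. Let $p_i\in t(R)$ be the vertex of type $I-\{a\}$ that contains $x_i$. Then $p_i,p_{i+1}\in t(R_i)$ and $p_5=gp_1$. Let $\alpha_i$ be the set of edges in the image of $t(R_i)$ in $\Omega_R$. Lemma~\ref{otto covers}(2) yields $\alpha_i$--paths $\gamma_i$ in $\widehat\Omega_R=N_R\bs t(R)$, from the image of $p_i$ to that of $p_{i+1}$, whose concatenation is null-homotopic.

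The lift of $\gamma_i$ that starts at $p_i$ ends at $g_i^{-1}p_{i+1}$ for some $g_i\in N_R$. By Lemma~\ref{matching}(3), this lift stays in $t(R_i)$, and $g_i\in\L_{R_i}$. The concatenation lifts to a loop, so $g_1^{-1}g_2^{-1}g_3^{-1}g_4^{-1}p_5=p_1$. Hence $g=g_4g_3g_2g_1$. It follows that
\[ R_1,\qquad g_1^{-1}R_2,\qquad (g_2g_1)^{-1}R_3,\qquad (g_3g_2g_1)^{-1}R_4=g^{-1}R_4 \]
form a quadrilateral. Indeed, consecutive ones share the chambers $g_1^{-1}x_2$, $(g_2g_1)^{-1}x_3$, $(g_3g_2g_1)^{-1}x_4$ and $x_1$. This is the required lift.
\end{proof}

A filled system for the complete graph on $I$ is finite. Adding the missing edges one at a time, we therefore obtain:

\begin{cor}\label{finite quotient}
Let $(\C,\L)$ be a filled $\Theta$--system. There is a finite-index subgroup $N\lhd\L$ such that $N\bs\C$ satisfies~{\rm (Q)}, and $N\cap\L_R$ is trivial whenever the type of $R$ is a clique of $\Theta$.
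\end{cor}

\section{Proof of the \protect\hyperlink{main}{Theorem}.}

In this section, $\G$ is an arbitrary finite graph, and $H$ is a residually finite group with a tame action on $A=A_{\G}$, with constant $\kappa$.

There are finitely many $H$--orbits of pairs $(x,\ell)$, where $x$ is a point of a line $\ell$. So the stabiliser $H_{\ell}$ has finitely many orbits on $\ell$, which makes it two-ended and undistorted. Similarly, the stabiliser $H_w$ of a wall has finitely many orbits on $P_w$, and it is finitely generated. Only finitely many conjugacy classes of finite-order elements fix a point or preserve a line. Passing to a finite-index subgroup, we can thus assume that $H$ acts freely on $A$ and that each $H_{\ell}$ is infinite cyclic.

\begin{lem}\label{twists}
For every wall $w$, the elements of $H$ that preserve each line of $w$ form an infinite cyclic group $\gen{z_w}$. Moreover:
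\begin{enumerate}
\item we have $z_u=z_w^{\pm 1}$ if and only if $u=w$;
\item $z_u$ and $z_w$ commute if and only if $u$ and $w$ are equal or cross;
\item the stabiliser in $H_w$ of a level acts on $Z_w$ through a finite group.
\end{enumerate}
\end{lem}
\begin{proof}
Pick $\ell\in w$ and write $H_{\ell}=\gen{z}$. For any $\ell'\in w$, the lines $z^k\ell'$ are at uniformly bounded Hausdorff distance from $\ell$. So there are finitely many of them, and a power of $z$ preserves $\ell'$. Taking $\ell'=g\ell$ with $g\in H_w$, we obtain $z^m=gz^ng^{-1}$ for some $m,n\neq 0$. As $\gen{z}$ is undistorted, comparing stable word lengths gives $|m|=|n|$. Now, $H_w$ is finitely generated and has finitely many orbits of lines in $w$. Hence some nontrivial subgroup of $\gen{z}$ is normal in $H_w$ and preserves one line from each orbit. It then preserves all lines of $w$, which proves the first assertion.

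Note that $hz_wh^{-1}=z_{hw}^{\pm 1}$ for all $h\in H$, and that $\gen{z_w}$ acts on $Z_w$ freely and with finitely many orbits. Part~(1) holds because the lines of $w$ are at finite Hausdorff distance from the orbits of $\gen{z_w}$ in $A$.

If $u$ and $w$ cross, then $z_u$ and $z_w$ preserve a $2$--dimensional standard flat, and they act on different factors of it. They commute because $H$ acts freely. Conversely, if they commute, then $z_u$ preserves $w$ by part~(1). So the lines of $u$ stay at bounded distance from $P_w$, and some hyperplane of $u$ separates points of $P_w$. This proves part~(2).

Finally, an element of $H_w$ normalises $\gen{z_w}$. Its action on $Z_w$ is thus determined by a sign and by the images of finitely many levels. If it fixes a given level, the Lipschitz bound leaves finitely many possibilities for these images. This proves part~(3).
\end{proof}

Up to the action of $H$, there are finitely many pairs of distinct walls $u,w$ with $d(P_u,P_w)\leq\kappa+1$. By residual finiteness and Lemma~\ref{twists}, there is a finite-index subgroup $\L\lhd H$ that contains none of the corresponding elements $z_uz_w^{\pm 1}$, and none of the corresponding nontrivial commutators $[z_u,z_w]$. This is our last use of residual finiteness.

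Let $I$ be the finite set of $\L$--orbits of walls, which we call \emph{colours}. Lines, edges and hyperplanes inherit the colour of their wall. Let $\Delta$ be the graph on $I$ in which two colours are adjacent if they contain crossing walls. If $u$ and $u'$ have the same colour, then $z_u$ and $z_{u'}$ have the same image in $H/\L$, up to inversion. Our choice of $\L$ therefore ensures that $\Delta$ has no loops, and that:
\begin{itemize}
\item[(S1)] distinct walls $u,w$ with $d(P_u,P_w)\leq\kappa+1$ have distinct colours;
\item[(S2)] two walls passing through a common point cross if and only if their colours are adjacent in $\Delta$.
\end{itemize}
For $x,y\in A$, write $x\sim_i y$ if $x=y$ or if $x,y$ lie on a line of colour $i$. By~(S1), this makes $A$ into a chamber system over $I$. The $J$--residue through $x$ consists of the points that are separated from $x$ only by hyperplanes with colours in $J$. In particular, residues are convex.

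\begin{lem}\label{is a system}
The pair $(A,\L)$ is a $\Delta$--system.
\end{lem}
\begin{proof}
Condition~(C) is immediate from~(S2).

\smallskip\noindent
\emph{Condition~{\rm (Q)}.} Let $(R_i)$ be a quadrilateral, and let $\mathscr{S}$ be the set of hyperplanes separating $R_1$ from $R_3$. For $j=2,4$, pick a point of $R_j\cap R_3$. Let $y_j$ be its gate-projection to $R_1$, and let $y_j'$ be the gate-projection of $y_j$ to $R_3$. By convexity, $y_j$ and $y_j'$ lie in $R_j$. The hyperplanes separating them are exactly those of $\mathscr{S}$.

A hyperplane separating $y_2$ from $y_4$ does not lie in $\mathscr{S}$. So it also separates $y_2'$ from $y_4'$, and it is transverse to all elements of $\mathscr{S}$. Let $S$ be the set of colours of these hyperplanes, and let $S'$ be the set of colours occurring in $\mathscr{S}$. Then $S\cu J_1\cap J_3$, $S'\cu J_2\cap J_4$ and $S\perp S'$. The $(S\cup S')$--residue through $y_2$ contains $y_2'$, $y_4$ and $y_4'$, as required.

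\smallskip\noindent
\emph{Condition~{\rm (T)}.} Suppose that $a,b$ are not adjacent and that $T_{ab}(R)$ contains a cycle. Pick a point in each edge of the cycle, and join consecutive points by geodesics. These geodesics alternate between two kinds: those that cross a hyperplane of colour $a$ and none of colour $b$, and those that do the opposite. Their concatenation is a closed path, so it crosses each hyperplane an even number of times.

Choose two crossings of a single hyperplane $\mathfrak{h}$ of colour $a$ or $b$, so that the subpath between them is as short as possible. They occur in distinct geodesics of the same kind, so the subpath crosses a hyperplane $\mathfrak{u}$ of the other colour. Since $\mathfrak{u}$ is not transverse to $\mathfrak{h}$, the subpath begins and ends on the same side of $\mathfrak{u}$. It then crosses $\mathfrak{u}$ twice, contradicting our choice.

\smallskip\noindent
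\emph{Condition~{\rm (H)}.} Let $F$ be a $J$--residue. Let $\Sigma$ be the set of vertices of $\G$ that are adjacent to the labels of all edges of $F$. For $g\in A_{\Sigma}$, the right translate $Fg$ is a parallel copy of $F$. If a wall with colour in $J^{\perp}$ passes through a point of $Fg$, then repeated use of~(S2) shows that it passes through all of $Fg$ and crosses the walls of all its edges. Its label thus lies in $\Sigma$. Consequently, the $J^{\perp}$--residue through a point $x\in F$ is contained in $xA_{\Sigma}$. By~(C), each $J$--residue in the $(J\cup J^{\perp})$--residue of $F$ then contains some $Fg$. So it suffices to find a finite-index subgroup of $\L_F$ that preserves $Fg$ for all $g\in A_{\Sigma}$.

For $s\in\Sigma$, the lines labelled $s$ through the points of $Fg$ belong to a single wall $u(g,s)$. The sets $Fgs^k$ are the intersections of the union of these lines with the levels of $u(g,s)$. If $m\in\L$ preserves $Fg$, then it preserves $u(g,s)$ by~(S1), and so it permutes the sets $Fgs^k$.

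Call $s$ \emph{central} if it is adjacent to all other vertices of $\Sigma$. In this case $u(g,s)=u(1,s)$ for all $g\in A_{\Sigma}$. By Lemma~\ref{twists}(3), some finite-index subgroup $M\leq\L_F$ fixes all levels of $u(1,s)$ for all central $s$.

Suppose that $m\in M$ preserves $Fg$, and consider $s\in\Sigma$ and $\epsilon=\pm 1$. We have $m(Fgs^{\epsilon})=Fgs^k$ with $|k|\leq\kappa$. If $s$ is central, then $k=\epsilon$. Otherwise, pick $s'\in\Sigma-\{s\}$ not adjacent to $s$, and set $u'=u(gs^{\epsilon},s')$. The wall $u'$ passes through $Fgs^{\epsilon}$ and the wall $mu'$ passes through $Fgs^k$, so $mu'=u'$ by~(S1). Since $u'$ is distinct from $u(g,s)$ and does not cross it, $P_{u'}$ contains at most one point of each line of $u(g,s)$. Hence $k=\epsilon$ again. By induction on the length of $g$, the group $M$ preserves all sets $Fg$.
\end{proof}

For each wall $w$, set $y_w:=z_w^{3[H:\L]}\in\L$. We can now eliminate the holonomy.

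\begin{prop}\label{no holonomy}
There is a finite-index subgroup $N\leq\L$ such that, for every wall $w$, each element of $N\cap H_w$ acts on $Z_w$ as a power of $y_w$.
\end{prop}
\begin{proof}
Let $R$ be a residue whose type is a clique $J$ of $\Delta$, and pick $x\in R$. By~(S1) and~(S2), the lines through $x$ with colours in $J$ span a standard flat. Any further wall with colour in $J$ passing through a point of this flat would cross all its walls, and so it would pass through $x$. Hence $R$ is equal to this flat.

Let $N_R$ be generated by the elements $y_w$, where $w$ varies among the walls of the lines in $R$. Each generator acts on its own factor of $R$, freely and with finitely many orbits. The first two hypotheses of Proposition~\ref{filling} follow, with $\Theta=\Theta'=\Delta$.

The quotient $N_R\bs R$ is a product of finite sets indexed by $J$, some of which may be singletons, and its residues are subproducts. Given a quadrilateral in it, set $S=J_1\cap J_3$ and $S'=(J_2\cap J_4)-S$. Any other element of $J$ is missing from two consecutive types $J_i$, so the projections of all four residues to the corresponding factor have a point in common. Fixing these coordinates, we obtain the residue required by~(Q).

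Now apply Proposition~\ref{filling}, and then Corollary~\ref{finite quotient}. We obtain a finite-index subgroup $N\lhd\L$ such that $N\bs A$ satisfies~(Q), and such that $N\cap H_{\ell}=\gen{y_w}$ for every wall $w$ and every line $\ell\in w$.

Let $w$ have colour $i$, and consider $n\in N\cap H_w$ and $x\in\ell\in w$. Let $x'\in\ell$ be the point in the same level as $nx$. Each level of $w$ lies in an $(I-\{i\})$--residue. So the images of $x$ and $x'$ in $N\bs A$ lie in a common $\{i\}$--residue and in a common $(I-\{i\})$--residue. By Lemma~\ref{consequences}(1), they coincide. An element of $N$ taking $x$ to $x'$ preserves $\ell$ by~(S1), so it lies in $\gen{y_w}$. We conclude that $n$ preserves each $\gen{y_w}$--orbit in $Z_w$.

If we had $nz_wn^{-1}=z_w^{-1}$, then $n$ would take the orbit of $z_w\zeta$ to that of $z_w^{-1}\zeta$, for any level $\zeta$. These orbits are distinct because $z_w^2\notin\gen{y_w}$. Hence $n$ commutes with $z_w$, and it acts on each $\gen{y_w}$--orbit as a power of $y_w$. The exponent is the same for all orbits, since all powers of $n$ are $\kappa$--Lipschitz.
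\end{proof}

\begin{thm}\label{general}
Let $\G$ be a finite graph, and let $H$ be a residually finite group with a tame action on $A_{\G}$. Then a finite-index subgroup of $H$ acts freely and cocompactly on $X_{\G}$ with special quotient. In particular, $H$ is commensurable with $A_{\G}$.
\end{thm}
\begin{proof}
Let $N$ be as in Proposition~\ref{no holonomy}. The action of $y_w$ on $Z_w$ is conjugate to a nontrivial translation of $\Z$, so it is a power of a transitive permutation $\sigma_w$ of $Z_w$. The group $N\cap H_w$ commutes with $\sigma_w$. We can therefore choose these permutations so that $n\sigma_wn^{-1}=\sigma_{nw}$ for all $n\in N$.

Given $x\in A$ and a vertex $s$ of $\G$, let $w$ be the wall of $x\gen{s}$. Define $x\ast s$ to be the point of $x\gen{s}$ whose level is the image under $\sigma_w$ of the level of $x$. Adjacent vertices of $\G$ give commuting permutations, so this defines a right action of the group $A$ on the set $A$. The action is transitive, as $\gen{s}$ is transitive on each line labelled $s$. It is also free: for a reduced word in nontrivial syllables, we have
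\[ x\ast(s_1^{k_1}\cdots s_m^{k_m})=x\,s_1^{k_1'}\cdots s_m^{k_m'} \]
with all $k_j'\neq 0$, and the new word is again reduced.

The oriented edges from $x$ to $x\ast s$ thus form the $1$--skeleton of a cube complex $X'\cong X_{\G}$, with the same standard flats as before. The group $N$ acts cocompactly on $X'$, preserving colours and orientations of edges. An element preserving a cube fixes its initial vertex, so the action is free.

Send each oriented edge of $N\bs X'$ to the loop of its colour in the Salvetti complex of $A_{\Delta}$. This extends to a cubical map. On vertex links, it is injective by~(S1) and has full image by~(S2). It is therefore a local isometry, and $N\bs X'$ is special \cite{HW}. The last assertion follows from Theorem~\ref{shepherd}.
\end{proof}

\begin{proof}[Proof of the \protect\hyperlink{main}{Theorem}]
If $A_{\G}\cong\Z$, then $H$ is virtually $\Z$ and all four conditions hold. Otherwise, Lemma~\ref{tame exists} and Theorem~\ref{general} show that $(1)\Rightarrow(3)$, and Theorem~\ref{shepherd} shows that $(3)\Rightarrow(4)$. Right-angled Artin groups are linear and linearity is a commensurability invariant, so $(4)\Rightarrow(2)$. Finally, $(2)\Rightarrow(1)$ is Malcev's theorem.
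\end{proof}

\begin{proof}[Proof of the \protect\hyperlink{corollary}{Corollary}]
If no two vertices of $\G$ have the same link, then automorphisms of $X_{\G}$ take lines to lines (see the proof of \cite[Lemma~2.3]{Fio}), and so they are flat-preserving. Thus uniform lattices act tamely, and case~(1) follows from Theorem~\ref{general}. In case~(2), the group $H$ is finitely generated and quasi-isometric to $A_{\G}$ by \cite[Theorem~1]{HH}, so the \hyperlink{main}{Theorem} applies.
\end{proof}

\section{Proof of the \protect\hyperlink{negative}{Proposition}.}

We now construct tame actions whose holonomy survives in all finite-index subgroups. Suppose that $\G$ contains an induced $4$--cycle with vertex set $\{p,q,r,s\}$, where $p$ is opposite to $q$.

By \cite{BM,Wise-CSC}, there are regular trees $T_1,T_2$ of finite degrees $d_1,d_2$, and a torsion-free uniform lattice $\L_0\leq\aut T_1\times\aut T_2$ whose projection to $\aut T_1$ is not discrete. Finite-index subgroups of $\L_0$ have the same property, so we can assume that $\L_0$ preserves the bipartitions of both trees.

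Set $C_p=C_q=\Z/d_1\Z$ and $C_r=C_s=\Z/d_2\Z$, and let $C_v$ be trivial for all other vertices $v$ of $\G$. We identify $T_1$ and $T_2$ with the Bass--Serre trees of the two factors of
\[ W:=(C_p\ast C_q)\times(C_r\ast C_s). \]
Then $W$ is the set of pairs formed by an edge of $T_1$ and an edge of $T_2$. The group $\L_0$ acts on this set freely and with finitely many orbits, permuting the left cosets of each $C_v$. Hence it also permutes the left cosets of each subgroup $W_v:=\gen{C_u\mid u\in\St v}$.

Let $\widehat\G$ be the infinite graph whose vertices are the pairs $(v,cW_v)$, with $v$ a vertex of $\G$ and $c\in W$. We join $(u,cW_u)$ to $(v,cW_v)$ whenever $u,v$ are adjacent in $\G$ and $c\in W$. Both $W$ and $\L_0$ act on $\widehat\G$, so we can define:
\[ G:=A_{\widehat\G}\rtimes W, \qquad\qquad H:=A_{\widehat\G}\rtimes\L_0. \]
The group $H$ is torsion-free. Write $a_v$ for the generator of $A_{\widehat\G}$ corresponding to $(v,W_v)$. The group $G$ is obtained from $W$ by adding the generators $a_v$, subject to the relations $[a_v,W_v]=1$, and $[a_u,a_v]=1$ for adjacent $u,v$. In other words, $G$ is the graph product over $\G$ of the groups $G_v:=\gen{a_v}\times C_v$.

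\begin{lem}\label{H is tame}
The group $H$ has a tame action on $A_{\G}$ with the following property. Every finite-index subgroup of $H$ contains an element that preserves a wall $w$, and acts on $Z_w$ as a nontrivial permutation with infinitely many fixed points.
\end{lem}
\begin{proof}
Write the elements of $G$ as pairs $(k,c)\in A_{\widehat\G}\times W$, and let $H$ act on $G$ by $(k',\lambda)\cdot(k,c)=(k'\lambda(k),\lambda c)$. This action is free and has finitely many orbits. Right multiplication by $a_v$ multiplies $k$ by the generator corresponding to $(v,cW_v)$, so it commutes with the action. The action also permutes the left cosets of each $C_v$. Hence $H$ permutes the left cosets of each $G_v$, and it acts isometrically for the generating set formed by the elements $a_v$ and the groups $C_v$.

Choose bi-Lipschitz bijections $\beta_v\colon G_v\to\Z$ taking the identity to $0$. Applying them to the syllables of reduced words, we obtain a bijection $\beta\colon G\to A_{\G}$, as in \cite{JS}. If $g$ is the shortest element of $gG_v$, then $\beta(gh)=\beta(g)v^{\beta_v(h)}$ for all $h\in G_v$. Thus $\beta$ is bi-Lipschitz, and it takes the left cosets of $G_v$ onto the lines labelled $v$. It follows that $\beta$ conjugates the action of $H$ on $G$ to a tame action on $A_{\G}$.

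Let $H'\leq H$ have finite index. The projection of $H'\cap\L_0$ to $\aut T_1$ is not discrete, so some $\lambda\in H'\cap\L_0$ fixes an edge of $T_1$ and acts nontrivially on $T_1$. Then $\lambda$ fixes some edge $e$ and moves another edge at an endpoint $x$ of $e$. Up to swapping $p$ and $q$, the vertex $x$ is a coset of $C_p$.

Pick an edge $f$ of $T_2$, and set $c=(e,f)\in W$. The coset $cW_p$ consists of all pairs whose first entry contains $x$. It is preserved by $\lambda$, so $\lambda$ fixes the generator $a\in A_{\widehat\G}$ corresponding to $(p,cW_p)$. The coset $cG_p$ consists of the elements $(a^j,(e',f))$, where $j\in\Z$ and $e'$ is an edge at $x$. The element $\lambda$ takes $(a^j,(e',f))$ to $(a^j,(\lambda e',\lambda f))$. The latter is obtained from $(a^j,(\lambda e',f))$ by right multiplication by an element of $C_r\ast C_s$, and $r,s\in\lk p$.

Therefore $\lambda$ preserves the wall of the line $\beta(cG_p)$, and it acts on its levels by $(j,e')\mapsto(j,\lambda e')$. This permutation is nontrivial and fixes all levels $(j,e)$.
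\end{proof}

This gives the \hyperlink{negative}{Proposition}, in the following form.

\begin{prop}\label{counterexample}
The torsion-free group $H$ is quasi-isometric to $A_{\G}$. If $\out A_{\G}$ is finite, then no finite-index subgroup of $H$ acts properly and cocompactly on $X_{\G}$ by automorphisms.
\end{prop}
\begin{proof}
The first statement follows from Lemma~\ref{H is tame}. Suppose that $\out A_{\G}$ is finite and that a finite-index subgroup $H'\leq H$ has such an action. No two vertices of $\G$ have the same link, as this would give a transvection of infinite order in $\out A_{\G}$. So, as in the proof of the \hyperlink{corollary}{Corollary}, this action of $H'$ is tame. By Lemma~\ref{tame exists}, it is conjugate by a flat-preserving bijection to the action of Lemma~\ref{H is tame}.

Some automorphism of $X_{\G}$ then preserves a wall, and acts on its levels nontrivially and with infinitely many fixed points. This is impossible, since it acts on the levels as an isometry of $\Z$.
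\end{proof}

\end{document}
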